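\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\rtsp}{rtsp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\RV}{RV}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{quintro}[thmintro]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{qu}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\newtheorem*{claima*}{Claim~A}
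\newtheorem*{claimb*}{Claim~B}
\newtheorem*{claimc*}{Claim~C}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}

\begin{document}

\title{Riso-stratifications are bi-Lipschitz trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the canonical stratification which Bradley-Williams and Halupczok obtain from spherically complete valued fields is locally bi-Lipschitz trivial, for complex algebraic sets and for sets definable in polynomially bounded o-minimal structures. Over $\CC$, its strata are exactly the orbits of the Lipschitz flows preserving the given set. We also show that riso-triviality implies definable riso-triviality in algebraically closed and in power-bounded $T$-convex valued fields.
\end{abstract}

\maketitle
\setcounter{thmintro}{-1}

In a spherically complete valued field, one can construct maps point by point without having a formula for the result. Bradley-Williams and Halupczok showed that Hensel minimal fields of residue characteristic $0$ have spherically complete elementary extensions \cite{BWH1}, and they used this freedom to attach a canonical stratification to a singular set \cite{BWH2}.

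Their construction is as follows. Let $X$ be a constructible subset of $\CC^n$, or a subset of $\RR^n$ definable in a polynomially bounded o-minimal structure, or a finite tuple of such sets. Extend the ground field to a spherically complete field whose maximal ideal $\mm$ consists of the infinitesimals. A \emph{risometry} is a bijection $g$ satisfying
\[
|g(x)-g(y)-(x-y)|<|x-y|\qquad\text{for all }x\ne y,
\]
where $|\cdot|$ is the valuation. The \emph{riso-triviality space} $\rtsp_p(X)$ at a standard point $p$ is the largest vector space along which $X$ can be made translation invariant by a risometry of $p+\mm^n$. The sets $\Sh_d=\{p:\dim\rtsp_p(X)=d\}$ form the \emph{shadow} of $X$. Adding the shadow to $X$ and repeating, one arrives after finitely many steps at the \emph{riso-stratification} $(S_0,\dots,S_n)$. Each $S_d$ is a definable manifold of dimension $d$ or empty, and at $p\in S_d$ the tuple $(X,S_0,\dots,S_n)$ is riso-trivial along $T_pS_d$.

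The risometries here are set-theoretic maps on a totally disconnected space containing only one standard point. So it is not clear how much they say about $X$ itself.

\begin{quintro}\label{Q}
Does riso-triviality yield a bi-Lipschitz trivialization on an actual neighbourhood of $p$? Can a risometry between definable sets be replaced by a definable one?
\end{quintro}

Riso-stratifications satisfy Whitney's conditions \cite{BWH2}, which gives topological triviality. Already Verdier's condition is left open in \cite[Section~1.5]{BWH2}. Stratifications with bi-Lipschitz triviality were constructed by Mostowski \cite{Mos} over $\CC$, and in \cite{Par,NV,HY} over $\RR$; see \cite{Val} for generic definable bi-Lipschitz triviality. These constructions depend on choices and introduce additional strata. The second part of Question~\ref{Q}, for trivializations, asks whether riso-triviality agrees with the definable notion of \cite{Hal}. This is raised in \cite[Section~1.3]{BWH2}, where it is open even for $\CC(\!(t^\QQ)\!)$.

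We answer both parts positively. Over $\CC$, riso-triviality has a description which does not mention valued fields.

\begin{thmintro}\label{t.C}
Let $X$ be a finite tuple of constructible subsets of $\CC^n$, and let $p\in\CC^n$. Then
\[
\rtsp_p(X)=\{v(p): v\text{ is a Lipschitz vector field near $p$ whose local flow preserves }X\}.
\]
\end{thmintro}

This fails over $\RR$, where a riso-stratification need not be a Verdier stratification (Example~\ref{exa}). What holds there is an equivalence with almost isometric homeomorphisms.

\begin{thmintro}\label{t.R}
Let $X=(X_i)_i$ and $Y=(Y_i)_i$ be finite tuples of subsets of $\RR^n$, definable in a polynomially bounded o-minimal expansion of the real field. The following are equivalent.
\begin{enumerate}
\item Some risometry of $\mm^n$ fixes $0$ and carries $X$ to $Y$.
\item There are $\alpha>0$ and a definable family of homeomorphisms $\Phi_r\colon\RR^n\to\RR^n$, for small $r>0$, such that $\Phi_r(0)=0$, the map $\Phi_r-\id$ is $r^\alpha$-Lipschitz, and $x\in X_i\iff\Phi_r(x)\in Y_i$ whenever $\|x\|\le r$.
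\end{enumerate}
\end{thmintro}

\begin{corintro}\label{c.strat}
Let $X$ be as in Theorem~\ref{t.C} or Theorem~\ref{t.R}, with riso-stratification $(S_d)_d$. Let $p\in S_d$, and take affine coordinates $(u,y)$ centred at $p$ with $T_pS_d=\{y=0\}$. For every $\varepsilon>0$, there is a bi-Lipschitz homeomorphism $\Phi$ between neighbourhoods of $p$ which preserves $u$, is the identity on $\{u=0\}$, and carries the cylinder over the slice $\{u=0\}$ of $(X,S_0,\dots,S_n)$ to $(X,S_0,\dots,S_n)$, and for which $\Phi-\id$ is $\varepsilon$-Lipschitz. Moreover:
\begin{itemize}
\item Over $\RR$, the map $\Phi$ can be taken definable.
\item Over $\CC$, we have $S_d=\Sh_d$, so no iteration is needed. The stratification satisfies Verdier's condition, and the connected components of the $S_d$ are the orbits of the local Lipschitz flows preserving $X$.
\end{itemize}
\end{corintro}

Thus, over $\CC$, the riso-stratification is the coarsest stratification along which $X$ can be trivialized by Lipschitz vector fields. In particular, it depends only on the local analytic structure. (Independence of the embedding is the subject of recent work of Monreal \cite{Mon}.)

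Our last result concerns the valued field itself. Here, definable means definable with parameters.

\begin{thmintro}\label{t.def}
Let $K$ be a spherically complete non-trivially valued field of residue characteristic $0$ which is either algebraically closed, in the valued field language, or $T$-convex for a power-bounded $T$. If two definable maps from balls in $K^n$ to $\RV^{\mathrm{eq}}$ are related by a risometry, then they are related by a definable risometry. Moreover, riso-triviality of such a map is always witnessed by a definable risometry.
\end{thmintro}

All three theorems rest on one observation: the possible images of a point under risometries can be described one coordinate at a time, each coordinate ranging over a ball or a singleton (Lemma~\ref{l.tri}). It then remains to choose centres for families of balls. We choose them polynomially in Section~\ref{s.C}, by McShane's formula in Section~\ref{s.R}, and by averaging in Section~\ref{s.def}. The polynomial motions of Section~\ref{s.C} are related to the arc-wise analytic t-stratifications of \cite{CKH}. There, a stratification is constructed so as to have analytic trivializations, whereas we start from an arbitrary risometry.

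\section{Notations and Assumptions}

\begin{itemize}
\item $K$ is a non-trivially valued field with valuation ring $\OO$, maximal ideal $\mm$, and residue field $k$ of characteristic $0$. The valuation $|\cdot|$ is written multiplicatively and is extended to tuples by the maximum. Euclidean norms are written $\|\cdot\|$. A \emph{ball} is a set $B_{<r}(a)$ or $B_{\le r}(a)$ with $r\neq0$.
\item A \emph{module} is an $\OO$-submodule of $K$. We assume that $K$ is spherically complete. Then every chain of cosets of modules has a common point, and every coarsening of the valuation is spherically complete.
\item $K$ is of one of the two kinds in Theorem~\ref{t.def}, possibly with constants added. Both are $1$-h-minimal \cite[Section~6]{CHR}. We use the following consequences of quantifier elimination; see \cite{DL,vdD} for the $T$-convex case.
\begin{itemize}
\item[(P1)] The only definable additive subgroups of $k$ are $0$ and $k$. Hence every definable subgroup of $k^n$ is a vector subspace.
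\item[(P2)] A definable module is $0$, $K$, or a ball.
\item[(P3)] In an elementary extension, the algebraic closure of $K$ together with any set of field elements is an elementary substructure.
\end{itemize}
\item A map $f$ is \emph{contracting} if $|f(x)-f(y)|<|x-y|$ for all $x\ne y$. So a risometry is a bijection $g$ with $g-\id$ contracting. If $g$ maps a ball to itself and $g-\id$ is contracting, then $g$ is automatically onto, by the ultrametric fixed point theorem \cite{PC}. A risometry from a set $a+M^n$ to itself, $M$ a module, remains a risometry when extended by the identity.
\item A \emph{colouring} is a definable map $\chi$ from a ball in $K^n$, or from $K^n$, to $\RV^{\mathrm{eq}}$. A tuple of sets is identified with its tuple of indicator functions. A map $g$ \emph{carries} $\chi$ to $\chi'$ if $\chi'\circ g=\chi$.
\end{itemize}

Let $V\subseteq K^n$ be a vector subspace with reduction $\bar V\subseteq k^n$. A colouring $\chi$ is \emph{riso-trivial along $\bar V$} on a ball $B$ if there is a risometry $\psi\colon B\to B$, called a \emph{straightener}, such that $\chi$ is constant on each of the sets $\psi((x+V)\cap B)$. We call these sets \emph{leaves}. The difference of two distinct points of a leaf has residual direction in $\bar V$. Conjugating a translation by $\psi$ gives a risometry of $B$ which preserves $\chi$ and sends one of the two points to the other.

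We take the following results from \cite{BWH2}. Part~(2) consists of the Riso-Equivalence Theorem and the Riso-Triviality Theorem \cite[Section~3.1]{BWH2}. Part~(3) comes from the existence of t-stratifications \cite{Hal,CHR}.

\begin{theorem}\label{t.BWH}
\begin{enumerate}
\item Riso-triviality along $\bar V$ does not depend on the lift $V$. There is a largest space $\rtsp_B(\chi)\subseteq k^n$ along which $\chi$ is riso-trivial on $B$.
\item In a definable family of colourings of balls, the existence of a risometry between two members is a definable condition, and $\rtsp$ is a definable function. The same formulas work in all spherically complete models.
\item For each colouring $\chi$ and each $d\le n$, there is a definable set $S$ of dimension less than $d$ such that $\dim\rtsp_B(\chi)\ge d$ for every ball $B$ disjoint from $S$.
\end{enumerate}
\end{theorem}

We also need a standard normalization of straighteners (compare \cite{Hal,BWH2}).

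\begin{lem}\label{l.cyl}
Suppose that $\chi$ is riso-trivial along $\bar V$ on $B$, and that $\pi\colon K^n\to K^d$ is a coordinate projection whose reduction is bijective on $\bar V$. Then there is a straightener which satisfies $\pi\circ\psi=\pi$ and is the identity on a prescribed fibre of $\pi$ in $B$. In particular, $\pi$ maps each of its leaves bijectively onto $\pi(B)$, and $\chi\circ\psi$ is definable.
\end{lem}

\begin{proof}
After a translation and a linear change of coordinates over $\OO$, we have $\pi(u,y)=u$ and $V=\{y=0\}$, and the fibre is $\{u=0\}$. Let $\psi$ be any straightener. The risometry $\kappa(u,y)=(\pi\psi(u,y),y)$ preserves $\chi\circ\psi$. So $\psi_1=\psi\circ\kappa^{-1}$ is a straightener with $\pi\circ\psi_1=\pi$. Write $\psi_1(0,y)=(0,\psi_0(y))$. Then $\psi_1\circ(\id\times\psi_0^{-1})$ is as required, and it carries $(u,y)\mapsto\chi(0,y)$ to $\chi$.
\end{proof}

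\section{Lemmas}\label{s.lem}

In this section, $U\subseteq K^n$ is a ball containing $0$, and $\chi,\chi'$ are colourings of $U$ which are related by a risometry. For $a\in U$, set
\[
E(a):=\{g(a): g\colon U\to U\text{ is a risometry carrying $\chi$ to $\chi'$}\}.
\]
The relation $b\in E(a)$ is definable, uniformly in spherically complete models. To see this, add the indicator functions of $\{a\}$ and $\{b\}$ to $\chi$ and $\chi'$, and apply Theorem~\ref{t.BWH}(2).

Suppose that $B_{\le r}(a)\subseteq U$, and take $c\in K$ with $|c|=r$. For a risometry $g$ of this ball, the vector $\res((g(x)-x)/c)\in k^n$ does not depend on $x$, and it is additive in $g$. Let $W(a,r)$ be the group of vectors obtained from risometries preserving $\chi$. It is definable, so by (P1) it is a vector space, independent of $c$. For $b\in E(a)$, the colouring $\chi'$ yields the same space on $B_{\le r}(b)$.

\begin{lem}\label{l.W}
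The colouring $\chi$ is riso-trivial along $W(a,r)$ on $B_{<r}(a)$. In particular, $W(a,r)\subseteq W(a,r')$ for $r'<r$.
\end{lem}

\begin{proof}
Let $e\in\OO^n$ lift a non-zero vector $\bar e\in W(a,r)$, and let $\ell=a+Ke$. Apply Theorem~\ref{t.BWH}(3) with $d=1$ to the pair $(\chi,\ell)$, obtaining a finite set $S$. Since $k$ is infinite, some ball $B'=B_{<r}(a+uce)$ with $u\in\OO$ avoids $S$. The pair is riso-trivial on $B'$ along a non-zero space. This space is $k\bar e$, because $\ell\cap B'$ is a non-empty union of leaves. As $\res(u)\bar e\in W(a,r)$, there is a risometry from $B_{<r}(a)$ to $B'$ preserving $\chi$. Hence $\bar e\in\rtsp_{B_{<r}(a)}(\chi)$. The second assertion follows by moving $a$ along its leaf.
\end{proof}

Thus the spaces $W(a,r)$ form a flag. Call an order of the coordinates \emph{adapted at $a$} if, for every $d$, a member of this flag of dimension $d$ projects bijectively onto the first $d$ coordinates. Adapted orders exist by Gaussian elimination. Let $J_j(a)$ consist of $0$ and all $h\in K^\times$ such that $B_{\le|h|}(a)\subseteq U$ and $\dim W(a,|h|)\ge j$. By Lemma~\ref{l.W}, $J_1(a)\supseteq\dots\supseteq J_n(a)$ are modules.

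\begin{lem}\label{l.tri}
Suppose that the order of the coordinates is adapted at $a$. Let $b\in E(a)$ and $1\le j\le n$.
\begin{enumerate}
\item If $b'\in E(a)$ and $|b'_i-b_i|<|b'-b|$ for all $i<j$, then $b'-b\in J_j(a)^n$.
\item For each $h\in J_j(a)$, there is $b'\in E(a)$ with $|b'-b|=|h|$, $b'_i=b_i$ for $i<j$, and $b'_j=b_j+h$.
\end{enumerate}
Consequently, for every module $M$,
\[
\{b'_j: b'\in E(a)\cap(b+M^n),\ b'_i=b_i\text{ for }i<j\}=b_j+(M\cap J_j(a)).
\]
\end{lem}

\begin{proof}
(1) We may assume that $r:=|b'-b|\ne0$. Some risometry preserving $\chi'$ sends $b$ to $b'$, and it maps $B_{\le r}(b)$ to itself. So $W(a,r)$ contains a non-zero vector whose first $j-1$ coordinates vanish. Since the order is adapted, $\dim W(a,r)\ge j$.

(2) We may assume that $r:=|h|\neq0$. Put $d=\dim W(a,r)\ge j$, let $\pi$ be the projection onto the first $d$ coordinates, and let $e_j\in K^d$ be the $j$-th unit vector. The definition of $W(a,r)$ provides $b''\in E(a)\cap B_{\le r}(b)$ with $|\pi(b''-b)-he_j|<r$. By Lemma~\ref{l.W}, $\chi'$ is riso-trivial along $W(a,r)$ on $B_{<r}(b'')$. By Lemma~\ref{l.cyl}, the leaf of $b''$ contains a point $b'$ with $\pi(b')=\pi(b)+he_j$.
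\end{proof}

\begin{defn}
A \emph{partial solution} is a map $\varphi$ on a subset $A\subseteq U$ such that $\varphi-\id$ is contracting and $\varphi(x)\in E(x)$ for all $x\in A$. For $a\in U\setminus A$, let $E_\varphi(a)$ be the set of $b$ such that $\varphi\cup\{(a,b)\}$ is a partial solution, and set
\[
M_\varphi(a):=\{h\in K:|h|<|a-x|\text{ for all }x\in A\}.
\]
\end{defn}

A partial solution with domain $U$ is a risometry carrying $\chi$ to $\chi'$.

\begin{lem}\label{l.ext}
The set $E_\varphi(a)$ is non-empty, and it equals $E(a)\cap(b+M_\varphi(a)^n)$ for each of its points $b$.
\end{lem}

\begin{proof}
This is clear if $A=\emptyset$. Otherwise, $E_\varphi(a)$ is the intersection of $E(a)$ with the balls
\[
B_x:=B_{<|a-x|}(a+\varphi(x)-x),\qquad x\in A,
\]
which gives the second assertion. These balls form a chain, since $\varphi-\id$ is contracting. Each of them meets $E(a)$: if a risometry $g$ carries $\chi$ to $\chi'$ and $g(x)=\varphi(x)$, then $g(a)\in B_x$.

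We construct $b$ coordinate by coordinate, in an order adapted at $a$. Suppose that each $E(a)\cap B_x$ contains points beginning with $b_1,\dots,b_{j-1}$. By Lemma~\ref{l.tri}, the $j$-th coordinates of these points form a coset of a module. As $x$ varies, these cosets form a chain, and we take $b_j$ in its intersection.
\end{proof}

To extend a partial solution to many points simultaneously, we need to know how the choices at different points constrain each other.

\begin{defn}
Let $D\subseteq K^n$, and for $a\in D$ let $I(a)$ be a coset of a module $N(a)$. This family is \emph{coherent} if, for any distinct $a,a'\in D$, one of the following holds:
\begin{itemize}
\item $a-a'\in N(a)^n$ and $I(a)=I(a')$; or
\item $|z-z'|<|a-a'|$ for all $z\in I(a)$ and $z'\in I(a')$.
\end{itemize}
\end{defn}

\begin{lem}\label{l.coh}
Let $\varphi$ be a partial solution with domain $A$, and suppose that the order of the coordinates is adapted at every point of $D\subseteq U\setminus A$. Let $f_1,\dots,f_{j-1}\colon D\to K$ be contracting, and suppose that the sets
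\[
I(a):=\{b_j-a_j: b\in E_\varphi(a),\ b_i-a_i=f_i(a)\text{ for }i<j\},\qquad a\in D,
\]
are non-empty. Then they form a coherent family.
\end{lem}

\begin{proof}
By Lemmas~\ref{l.tri} and~\ref{l.ext}, $I(a)$ is a coset of $N(a)=M_\varphi(a)\cap J_j(a)$. Fix $a\ne a'$ in $D$, and put $\rho=|a-a'|$. By their definitions, $N(a)$ and $N(a')$ have the same elements of valuation at least $\rho$. So either they are equal and contain $B_{\le\rho}(0)$, or both are contained in $B_{<\rho}(0)$. It therefore suffices to find one pair $z\in I(a)$, $z'\in I(a')$ with $|z-z'|<\rho$.

Take $b\in E_\varphi(a)$ and $b''\in E_\varphi(a')$ whose first $j-1$ coordinates are the prescribed ones. Applying Lemma~\ref{l.ext} to $\varphi\cup\{(a,b)\}$, we find $b'\in E_\varphi(a')$ with
\[
|(b'-a')-(b-a)|<\rho.
\]
Since the $f_i$ are contracting, $|b'_i-b''_i|<\rho$ for $i<j$. If $|b'-b''|<\rho$, then $z=b_j-a_j$ and $z'=b''_j-a'_j$ will do.

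Otherwise, Lemma~\ref{l.tri}(1) and Lemma~\ref{l.ext} give $b'-b''\in N(a')^n$. Hence $B_{<\rho}(0)\subseteq M_\varphi(a')\cap J_i(a')$ for all $i\le j$. Using Lemma~\ref{l.tri}(2) for $i=1,\dots,j-1$ in turn, we move $b'$ inside $E_\varphi(a')$, by less than $\rho$, until its first $j-1$ coordinates are those of $b''$. Now take $z=b_j-a_j$ and $z'=b'_j-a'_j$.
\end{proof}

For $j=1$, the non-emptiness assumption holds by Lemma~\ref{l.ext}. If we find a contracting $f_j$ with $f_j(a)\in I(a)$, then it holds for $j+1$. After $n$ such steps, $a\mapsto a+(f_1(a),\dots,f_n(a))$ extends $\varphi$ to a partial solution on $A\cup D$.

The last lemma of this section is the place where it matters that the sets in Theorems~\ref{t.C} and~\ref{t.R} are defined without the valuation.

\begin{lem}\label{l.coarse}
Suppose that $\chi,\chi'$ are defined without the valuation, that $U=\mm^n$, and that $0\in E(0)$. Let $\OO\subseteq\OO'\ne K$ be a coarsening, with maximal ideal $\mm'$, and let $E'$ be defined like $E$ but with respect to $\OO'$. Then maps which are contracting for $\OO'$ are contracting for $\OO$, and $E'(a)\subseteq E(a)$ for $a\in(\mm')^n$.
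\end{lem}

\begin{proof}
The first assertion follows from $\mm'\subseteq\mm$. Let $g$ be an $\OO'$-risometry of $(\mm')^n$ and $g_0$ an $\OO$-risometry of $\mm^n$ fixing $0$, both carrying $\chi$ to $\chi'$. Then $g_0^{-1}\circ g$ is an $\OO$-risometry of $(\mm')^n$ preserving $\chi$. Extend it by the identity and compose with $g_0$. This extends $g$ to an $\OO$-risometry of $\mm^n$ carrying $\chi$ to $\chi'$.
\end{proof}

\section{Lipschitz vector fields}\label{s.C}

In this section, all valued fields are algebraically closed and contain $\CC$ in their valuation ring. They are elementarily equivalent over $\CC$, so by Theorem~\ref{t.BWH}(2) any spherically complete one computes $\rtsp_p(X)$. We take $K=\CC(\!(s^\RR)\!)$, with $|K^\times|=\RR_{>0}$, and we use Section~\ref{s.lem} with $U=\mm^n$ and $\chi=\chi'=X$.

A constructible set is a Boolean combination of Zariski closed sets obtained from it by taking closures and differences. These closures are the same for the Zariski, Euclidean and valuation topologies. So we may assume that the members $X_1,X_2,\dots$ of $X$ are Zariski closed. We write $\Lip_p(X)$ for the right hand side in Theorem~\ref{t.C}.

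\begin{lem}\label{l.flow}
The local flow of a Lipschitz vector field $v$ preserves a Zariski closed set $Z$ if and only if $dh_x(v(x))=0$ for all $x\in Z$ in the domain of $v$ and all polynomials $h$ vanishing on $Z$. In particular, $\Lip_p(X)$ is a complex vector space.
\end{lem}

\begin{proof}
Necessity is clear. Conversely, let $Y$ be an irreducible component of $Z$, and let $\Sigma=Y\cap\operatorname{Sing}Z$. The points whose trajectories meet $\Sigma$ form a set of Hausdorff dimension at most $2\dim Y-1$, so the remaining points of $Y$ are dense in $Y$. Their trajectories stay in $Y$, since $Y$ is closed and $v$ is tangent to the manifold $Y\setminus\Sigma$. By continuity, the flow preserves $Y$.
\end{proof}

\begin{prop}\label{p.easy}
We have $\Lip_p(X)\subseteq\rtsp_p(X)$.
\end{prop}

\begin{proof}
Take coordinates $(u,y)\in\CC^d\times\CC^{n-d}$ with $p=0$ and $\Lip_0(X)=\{y=0\}$. Choose Lipschitz fields $v_1,\dots,v_d$ whose flows preserve $X$ and whose values at $0$ are the first $d$ unit vectors. Taking linear combinations with Lipschitz coefficients, we may assume that their $u$-components are constant. Let $x(\tau)$ be the trajectory of $\sum u_iv_i$ starting at $(0,y)$, and set $\Phi(u,y)=x(1)$. Then
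\[
\Phi(u,y)-(u,y)=\int_0^1\sum_i u_i\bigl(v_i(x(\tau))-v_i(0)\bigr)\,d\tau .
\]
By Gronwall's inequality, $x(\tau)$ is uniformly Lipschitz in $(u,y)$. Hence $\Phi-\id$ is $O(r)$-Lipschitz on the ball of radius $r$ around $0$. So $\Phi$ is a bi-Lipschitz germ. It preserves $u$, fixes $\{u=0\}$ pointwise, and carries the cylinder $X'$ over $X\cap\{u=0\}$ to $X$.

To obtain a risometry, we use Robinson's field of asymptotic numbers. Let $\rho$ be a positive infinitesimal in an $\aleph_1$-saturated ultrapower ${}^*\CC$. Let $F$ be the residue field of the valuation ring $R=\{x:\|x\|\le\rho^{-N}\text{ for some }N\in\NN\}$, valued by the standard part of $\log_\rho\|x\|$. This field is algebraically closed and spherically complete (see \cite{Lux}; chains of balls have countable cofinality, so saturation applies). The map $R\to F$ has a $\CC$-algebra section, so the $F$-points of any complex algebraic set lift to $R$-points. Being Lipschitz, $\Phi$ and $\Phi^{-1}$ therefore induce mutually inverse maps on $\mm_F^n$ which match $X'$ with $X$. They are risometries by the $O(r)$ estimate.
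\end{proof}

For the other inclusion, we use a variant of the v+g-open sets of Hrushovski and Loeser \cite{HL}.

\begin{defn}
A definable set $Z\subseteq K^m$ is \emph{wide} if it is open and satisfies $Z(L,\OO'_L)\subseteq Z(L,\OO_L)$ whenever $L\supseteq K$ is algebraically closed and $\OO_L\subseteq\OO'_L$ are valuation rings of $L$ lying over $\OO$. Here $Z(L,\cdot)$ is the set defined by the same formula as $Z$.
\end{defn}

Sets of the form $\{|f|<|g|\}$, with $f,g$ polynomials, are wide. Wideness is preserved by finite intersections, coordinate projections, and preimages under rational maps on their domains.

For $a\in\mm^n$ and $\delta>0$, the set $E(a)+B_{<\delta}(0)$ is wide. Indeed, it is open. To check the inclusion, model completeness allows us to replace $(L,\OO_L)$ by a maximal immediate extension, and $\OO'_L$ by the corresponding coarsening. Then Lemma~\ref{l.coarse} applies.

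\begin{lem}\label{l.ann}
Suppose that a wide set $Z\subseteq K$ contains all but finitely many of the maximal open subballs of $B_{\le r}(c)$. Then there are $r'<r<r''$ such that $Z$ contains both annuli $\{r'<|t-c|<r\}$ and $\{r<|t-c|<r''\}$.
\end{lem}

\begin{proof}
We may assume that $c=0$ and $r=1$. Let $L=K(t)^{\mathrm{alg}}$, and let $\OO'_L$ extend the Gauss valuation. Then $t\in Z(L,\OO'_L)$. Compose this valuation with a valuation of its residue field which is trivial on $\CC$ and for which $\res(t)$ lies in the maximal ideal. For the resulting ring $\OO_L$, we have $t\in Z(L,\OO_L)$ and $r'<|t|<1$ for every real $r'<1$. By quantifier elimination, either $Z$ or its complement contains an annulus $\{r'<|t|<1\}$, and we have just excluded the complement. For the outer annulus, use $1/\res(t)$.
\end{proof}

\begin{lem}\label{l.poly}
Let $Z\subseteq K^2$ be wide, let $D\subseteq K$ be a closed ball, and let $N\ne0,K$ be a module. If the fibre $Z_t$ is a coset of $N$ for every $t\in D$, then there is a polynomial $q$ with $q(t)\in Z_t$ for all $t\in D$.
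\end{lem}

\begin{proof}
Since the value group is $\RR$, the module $N$ is a ball. In this proof, a \emph{disc} is a closed ball or a singleton contained in $D$. Call it \emph{good} if a polynomial as required exists on it. Singletons are good. A good disc other than $D$ lies in a strictly larger good disc: for singletons this is because $Z$ is open, and otherwise we apply Lemma~\ref{l.ann} to $\{t:q(t)\in Z_t\}$.

Suppose that $D$ is bad. The intersection of a chain of bad discs is a disc, by spherical completeness. It is bad, because every strictly larger disc contains a member of the chain. So there is a minimal bad disc, which we may take to be $\OO$.

We first find a rational function that works generically. Let $L=K(t)^{\mathrm{alg}}$ carry an extension of the Gauss valuation. The ball $Z_t(L)$ is invariant under the Galois group of $L$ over the henselization of $K(t)$. Averaging the conjugates of one of its points, we find a point of this ball in the henselization. As the valuation has rank one, $K(t)$ is dense in its henselization, so the ball contains some $f\in K(t)$.

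The set of $t\in K$ at which $f$ is defined and $f(t)\in Z_t$ is wide. By quantifier elimination, it contains all but finitely many residue classes of $\OO$. Let $C$ be a set of representatives of the exceptional classes. By Lemma~\ref{l.ann}, there is $r<1$ such that $f$ is defined and $f(t)\in Z_t$ on $\OO\setminus\bigcup_{c\in C}B_{<r}(c)$. Write
\[
f=g+\sum_{c\in C}f_c,
\]
where $f_c$ is the sum of the principal parts of $f$ at its poles in $B_{<r}(c)$, so that $g$ has no pole in $\OO$.

By minimality, some polynomial $q_c$ works on $B_{\le r}(c)$. On the circle $|t-c|=r$, the function $f-q_c$ takes its values in $N$. Expand it there as $\sum_i\alpha_i(t-c)^i$. The maximum of its valuation on the circle is $\max_i|\alpha_i|r^i$, so every term takes its values in $N$. The negative part of the expansion is $f_c$. Therefore
\[
f_c(t)\in N\ \text{ for }|t-c|\ge r,\qquad (f-f_c-q_c)(t)\in N\ \text{ for }|t-c|\le r.
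\]
It follows that $g\equiv q_c$ modulo $N$ on $B_{\le r}(c)$, and that $g\equiv f$ modulo $N$ on the part of $\OO$ outside these balls. Thus $g(t)\in Z_t$ on all of $\OO$. Since $g$ is a uniform limit of polynomials on $\OO$, the disc $\OO$ is good, a contradiction.
\end{proof}

In the next two propositions, we assume that
\begin{equation}\label{e.d}
\dim W(0,r)\ge d\quad\text{for all }0<r<1,
\end{equation}
and $\pi$ denotes the projection onto the first $d$ coordinates of a fixed order adapted at $0$.

\begin{prop}\label{p.motion}
Let $a_1=0,a_2,\dots,a_m\in\mm^n$ be distinct, let $u\in\CC^d$ and $0<R<1$, and let $0<\delta<1$ be smaller than all distances between the $a_i$. Then there are $\gamma_1,\dots,\gamma_m\in K[t]^n$ with $\gamma_i(0)=a_i$ and $\pi\gamma_1(t)=tu$ such that, for $|t|\le R$ and $l\ne i$,
\[
\gamma_i(t)\in E(a_i)+B_{<\delta}(0),\qquad
|(\gamma_i(t)-a_i)-(\gamma_l(t)-a_l)|<|a_i-a_l|.
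\]
\end{prop}

\begin{proof}
Suppose that $\gamma_1,\dots,\gamma_{i-1}$ have been found, and use an order adapted at $a_i$. The set
\[
Y:=\{(t,b): b\in E(a_i)+B_{<\delta}(0),\ |(b-a_i)-(\gamma_l(t)-a_l)|<|a_i-a_l|\text{ for }l<i\}
\]
is wide and contains $(0,a_i)$. Given $t$ with $|t|\le R$, choose $\varphi(a_l)\in E(a_l)$ at distance less than $\delta$ from $\gamma_l(t)$, for $l<i$. This is a partial solution, and $Y_t=E_\varphi(a_i)+B_{<\delta}(0)$. In particular, $Y_t\neq\emptyset$ by Lemma~\ref{l.ext}.

Consider the points of $Y_t$ with given first $j-1$ coordinates. If there are any, their $j$-th coordinates form a coset of
\[
N_j:=(M_\varphi(a_i)\cap J_j(a_i))+B_{<\delta}(0).
\]
Indeed, two such points at distance at least $\delta$ come from points of $E_\varphi(a_i)$ to which Lemma~\ref{l.tri}(1) applies, and Lemma~\ref{l.tri}(2) shows that the whole coset occurs. Note that $N_j$ does not depend on $t$.

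We now choose the coordinates $q_1,\dots,q_n$ of $\gamma_i$ in turn. Let $Z$ be the wide set of those $(t,z)$ for which some point of $Y_t$ begins with $q_1(t),\dots,q_{j-1}(t),z$. Inductively, $Z_t$ is a coset of $N_j$ for $|t|\le R$, and $Z_0$ contains the $j$-th coordinate of $a_i$. Lemma~\ref{l.poly} provides $q_j$, and adding a constant from $N_j$ gives it the right value at $0$. For $i=1$ and $j\le d$, we have $Z_t=\mm$ by \eqref{e.d}, so we can take $q_j(t)=tu_j$.
\end{proof}

To pass from finite sets to a neighbourhood, we use the finiteness principle of Fefferman and Shvartsman.

\begin{theorem}[{\cite{FS}}]\label{t.FS}
Let $F$ assign a non-empty compact convex subset of $\RR^N$ to each point of a metric space. If the restriction of $F$ to every set of at most $2^N$ points has a $C$-Lipschitz selection, with $C$ fixed, then $F$ has a Lipschitz selection.
\end{theorem}

\begin{prop}\label{p.hard}
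Under assumption \eqref{e.d}, we have $\pi(\Lip_0(X))=\CC^d$.
\end{prop}

\begin{proof}
Fix $u\in\CC^d$ and finitely many generators of the ideal of each $X_\nu$. For $C>0$, let $F_C(x)$ be the compact convex set of those $v\in\CC^n$ such that
\begin{itemize}
\item $\|v\|\le C$;
\item $dh_x(v)=0$ whenever $x\in X_\nu$ and $h$ is one of the generators for $X_\nu$; and
\item $\pi(v)=u$ if $x=0$.
\end{itemize}
By Theorem~\ref{t.FS} and Lemma~\ref{l.flow}, it suffices to find $C$ such that $F_C$ has a $C$-Lipschitz selection on every set of at most $4^n$ points of norm at most $1/C$.

Suppose that there is no such $C$. We may add the origin to each counterexample. Being a counterexample is a semi-algebraic condition. So curve selection yields real analytic arcs $\varepsilon(s)$ and $a_1(s)=0,a_2(s),\dots,a_m(s)$, all vanishing at $s=0$, such that for small $s>0$ the $a_i(s)$ are distinct and form a counterexample for $C=1/\varepsilon(s)$.

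View the $a_i$ as elements of $(s\CC\{s\})^n\subseteq\mm^n$, and let $k_{il}$ be the order of $a_i-a_l$. For small $s>0$, we have $a_i(s)\in X_\nu$ if and only if $a_i\in X_\nu(K)$. Consider the following linear system over $\CC\{s\}$, in unknown vectors $v_i$ and $w_{il}$:
\begin{equation}\label{e.sys}
\pi(v_1)=u,\qquad v_i-v_l=s^{k_{il}}w_{il}\quad(i\neq l),\qquad dh_{a_i}(v_i)=0,
\end{equation}
where $h$ runs over the generators for those $X_\nu$ containing $a_i$. A solution in $\CC\{s\}$ would give selections with bounded constants as $s\to0$, a contradiction.

Take $\gamma_i$ from Proposition~\ref{p.motion}, and set $v_i=\gamma_i'(0)$. For $|t|\le R$, the point $\gamma_i(t)$ is within $\delta$ of every $X_\nu(K)$ containing $a_i$, so $|h(\gamma_i(t))|<\delta$ for the relevant $h$. The Cauchy estimate for polynomials on $|t|\le R$ gives
\[
|v_i|\le1/R,\qquad |v_i-v_l|\le|a_i-a_l|/R,\qquad |dh_{a_i}(v_i)|\le\delta/R,
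\]
and we have $\pi(v_1)=u$. Thus, over $K$, the system \eqref{e.sys} can be solved up to an error $\delta/R$ by elements of valuation at most $1/R$.

This property is preserved by invertible row and column operations over the discrete valuation ring $\CC\{s\}$. These bring the system into the form $\alpha_jy_j=\beta_j$, where some $\alpha_j$ may be $0$. We obtain $|\beta_j|\le\max(\delta,|\alpha_j|)/R$. Letting $\delta\to0$ and $R\to1$ shows that $\alpha_j$ divides $\beta_j$ in $\CC\{s\}$. So \eqref{e.sys} has a solution in $\CC\{s\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
We may assume that $p=0$. As $\rtsp_0(X)\subseteq W(0,r)$ for $r<1$, condition \eqref{e.d} holds with $d=\dim\rtsp_0(X)$. Proposition~\ref{p.hard} gives $\dim\Lip_0(X)\ge d$, and Proposition~\ref{p.easy} then gives equality of the two spaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.strat} over $\CC$]
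The function $p\mapsto\dim\Lip_p(X)$ is lower semicontinuous. So the constructible set $Z_d:=\Sh_0\cup\dots\cup\Sh_d$ is Zariski closed.

\begin{claim*}
Every local Lipschitz flow preserving $X$ preserves $Z_d$.
\end{claim*}

Let $P(x)$ be the formula stating that $\dim W(x,r)>d$ for some $r$. It is invariant under risometries preserving $X$. It fails at every $q\in Z_d(\CC)$. Indeed, all non-zero infinitesimals have the same type over $\CC$, so otherwise $\dim W(q,r)>d$ for all $r<1$, and Proposition~\ref{p.hard} would give $\dim\Lip_q(X)>d$.

Now let $F$ be the field from the proof of Proposition~\ref{p.easy}. We check that $P$ holds at every $x\in F^n\setminus Z_d(F)$. By quantifier elimination, the condition $\dim\rtsp_{B_{<1}(x)}(X)>d$ is expressed by a fixed quantifier-free ring formula when $x$ lies in a trivially valued subfield containing $\CC$. This formula defines the complement of $Z_d$. So the condition holds for our $x$ in $L=F(\!(\epsilon^\QQ)\!)$ with the $\epsilon$-adic valuation. A straightener fixing $x$ is also a risometry for the composite of this valuation with that of $F$, and it restricts to small balls around $x$. Hence $P(x)$ holds in $L$ with the composite valuation, which is a spherically complete elementary extension of $F$.

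Let $(\phi_\tau)_\tau$ be a flow as in the claim, with vector field $v$, and let $q\in Z_d(\CC)$ lie in its domain. The map $\phi_\rho$ induces a risometry of $q+\mm_F^n$ preserving $X$. By the last two paragraphs, it sends $q$ into $Z_d(F)$. If $h$ vanishes on $Z_d$, it follows that $h(\phi_\rho(q))=\rho\,dh_q(v(q))+O(\rho^2)$ is zero in $F$, so $dh_q(v(q))=0$. Lemma~\ref{l.flow} now gives the claim.

By the claim and Theorem~\ref{t.C}, adding the shadow to $X$ changes no riso-triviality space. Thus $S_d=\Sh_d$, and $T_pS_d=\Lip_p(X)$ for $p\in S_d$. The map $\Phi$ constructed in Proposition~\ref{p.easy} is the required trivialization. It also shows that the flows act locally transitively on $S_d$, which identifies the orbits. Finally, the fields $v_1,\dots,v_d$ used there are tangent to all strata. A unit vector in $T_yS_d$, for $y\in S_d$ near $p$, has the form $\sum c_iv_i(y)$ with bounded $c_i$. For $x\in S_e$ near $p$, it is therefore within $O(\|x-y\|)$ of $\sum c_iv_i(x)\in T_xS_e$. This is Verdier's condition.
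\end{proof}

\section{Almost isometric homeomorphisms}\label{s.R}

Let $\LL$ be the language and $T$ the theory of the structure in Theorem~\ref{t.R}, with constants for all reals. By polynomial boundedness, every convex subring of a model of $T$ is $T$-convex. By \cite{DL}, the theory $T_{\mathrm{conv}}$ of models of $T$ with a proper convex subring is complete, and each of its formulas is equivalent to a Boolean combination of conditions $f(x)\in\mm$, where $f\ge0$ is a function definable in $T$. By \cite[Theorem~1]{BWH1}, each model of $T_{\mathrm{conv}}$ has a spherically complete immediate elementary extension.

In a model $K$, we allow parameters in $\LL$-definable sets. By o-minimality, an $\LL$-definable subset of $K$ which contains all positive elements outside $\mm$ also contains a positive element of $\mm$. We refer to this as \emph{overspill}.

\begin{proof}[Proof of Theorem~\ref{t.R}]
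Assume (2). For positive $r\in\mm$, the map $\Phi_r$ is a risometry fixing $0$. On each sphere $\{|x|=\lambda\}$ with $\lambda<1$, use some $\Phi_r$ with $\lambda<|r|<1$. Every $x\neq0$ is moved by less than $|x|$, so these maps together form a risometry as in (1).

Now assume (1). Add the set $\{0\}$ to both tuples, and use Section~\ref{s.lem} with $U=\mm^n$, $\chi=X$ and $\chi'=Y$. By Theorem~\ref{t.BWH}(2) and completeness, $0\in E(0)$ in every spherically complete model of $T_{\mathrm{conv}}$. We prove three claims.

\begin{claima*}
There is a family $E_\eta(a)$, definable in $T$ and increasing in $\eta>0$, such that $E(a)=\bigcup_{0<\eta\in\mm}E_\eta(a)$ in every spherically complete model.
\end{claima*}

\begin{claimb*}
In such a model, let $\varphi$ be an $\LL$-definable partial solution with domain $A$. Let $D\subseteq\mm^n\setminus A$ be an $\LL$-definable set at all of whose points the same order is adapted. Then $\varphi$ extends to an $\LL$-definable partial solution on $A\cup D$.
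\end{claimb*}

\begin{claimc*}
In some spherically complete model, there is an $\LL$-definable partial solution with domain $\{x:\|x\|\le t\}$, for some $t>0$.
\end{claimc*}

\begin{proof}[Proof of Claim A]
Write $x=(a,b)$, and express $b\in E(a)$ as a Boolean combination of conditions $f_i(x)\in\mm$. Let $\theta_N(x,\tau)$ state that $0<\tau<1$, that no $f_i(x)$ lies in $[\tau^N,\tau)$, and that the Boolean combination holds when each $f_i(x)\in\mm$ is replaced by $f_i(x)<\tau$. If $b\in E(a)$, then for every $N\geq1$ there is $\tau\in\mm$ satisfying $\theta_N(x,\tau)$: take $\tau^N$ larger than all those $f_i(x)$ which lie in $\mm$.

Conversely, there is $N$ such that $\theta_N(x,\tau)$ and $\tau\in\mm$ imply $b\in E(a)$. Otherwise, compactness gives a model, which we may take spherically complete, containing $x$, $\tau\in\mm$ and $\sigma$ such that $b\notin E(a)$, and such that $\theta_N(x,\tau)$ and $0<\sigma<\tau^N$ hold for all $N$. Let $\OO'$ be the convex hull of $\{\pm\tau^{-N}:N\in\NN\}$. This is a proper convex subring containing $\OO$, and $f_i(x)\in\mm'$ if and only if $f_i(x)<\tau$. So $b\in E'(a)$, contradicting Lemma~\ref{l.coarse}.

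For this $N$, let $E_\eta(a)$ be the set of $b$ satisfying $\theta_N(x,\tau)$ for some $\tau\le\eta$.
\end{proof}

\begin{proof}[Proof of Claim B]
Let $I(a)$ be the coherent family of Lemma~\ref{l.coh}, with $f_1,\dots,f_{j-1}$ being $\LL$-definable. It suffices to find an $\LL$-definable contracting selection $f_j$. Let $I_\eta(a)$ be the set of all $b_j-a_j$, where $b\in E_\eta(a)$, $b_i-a_i=f_i(a)$ for $i<j$, and
\[
\|(b-a)-(\varphi(x)-x)\|\le\eta\|a-x\|\quad\text{for all }x\in A.
\]
This family is $\LL$-definable and increasing in $\eta$. By Claim~A and overspill, $I(a)=\bigcup_{0<\eta\in\mm}I_\eta(a)$.

Consider the following condition on $\eta$: for all $a,a'\in D$, possibly equal, there are $z\in I_\eta(a)$ and $z'\in I_\eta(a')$ with $\|z-z'\|\le\eta\|a-a'\|$. By coherence, it holds for all positive $\eta\notin\mm$. By overspill, it holds for some positive $\eta\in\mm$, which we fix. Put $l(a)=\inf I_\eta(a)$ and $h(a)=\sup I_\eta(a)$. Since $I(a)$ is bounded, closed and convex, it contains $[l(a),h(a)]$. Moreover, $l(a')\le h(a)+\eta\|a-a'\|$ for all $a,a'\in D$. So McShane's formula \cite{McS}
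\[
f_j(a):=\sup_{a'\in D}\bigl(l(a')-\eta\|a-a'\|\bigr)
\]
defines an $\eta$-Lipschitz function with $l\le f_j\le h$. It is $\LL$-definable, and it is contracting because $\eta\in\mm$.
\end{proof}

\begin{proof}[Proof of Claim C]
The set on which a given order is adapted need not be $\LL$-definable. We get around this by using several valuations. The $n!$ formulas stating that an order is adapted at $x$ are Boolean combinations of finitely many conditions $g_1(x)\in\mm,\dots,g_m(x)\in\mm$, with $g_i\ge0$ definable in $T$. Choose a model $K$ of $T$ which is spherically complete for the convex hull of $\RR$ and contains positive elements $\varepsilon_0=1/2,\varepsilon_1,\dots,\varepsilon_{m+1}$ with $\varepsilon_\nu<\varepsilon_{\nu-1}^N$ for all $N$. For $1\le\nu\le m+1$, let $\OO_\nu$ be the convex hull of $\{\pm\varepsilon_{\nu-1}^{-N}:N\in\NN\}$. Then $\OO_1\subseteq\dots\subseteq\OO_{m+1}$, and each $(K,\OO_\nu)$ is a spherically complete model of $T_{\mathrm{conv}}$. Its maximal ideal $\mm_\nu$ contains $\varepsilon_\nu$ but not $\varepsilon_{\nu-1}$.

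Set $t=\varepsilon_{m+1}$. For each $x$ with $\|x\|\le t$, one of the $m+1$ intervals $[\varepsilon_\nu,\varepsilon_{\nu-1})$ contains no $g_i(x)$. Let $D_\nu$ be the set of those $x$ for which $\nu$ is the least such index. On $D_\nu$, we have $g_i(x)\in\mm_\nu$ if and only if $g_i(x)<\varepsilon_\nu$. Hence $D_\nu$ splits into finitely many $\LL$-definable sets, on each of which one order is adapted with respect to $\OO_\nu$.

Start with the empty map, and apply Claim~B to the pieces of $D_{m+1}$ using $\OO_{m+1}$, then to the pieces of $D_m$ using $\OO_m$, and so on. This is legitimate because, by Lemma~\ref{l.coarse}, a partial solution for $\OO_{\nu+1}$ is also one for $\OO_\nu$.
\end{proof}

The map $\varphi$ of Claim~C carries $X$ to $Y$, so it fixes $0$. By overspill, $\varphi-\id$ has an infinitesimal Lipschitz constant. Letting its parameters vary, we obtain a definable family of maps over $\RR$. Since $\RR\prec K$, for each real $\varepsilon>0$ some member $\varphi_c$ carries $X$ to $Y$ on a ball around $0$, with $\varphi_c-\id$ being $\varepsilon$-Lipschitz there. Let $\varepsilon(r)$ be the infimum of the constants achieved on the ball of radius $r$. This definable function tends to $0$ with $r$. By polynomial boundedness, $\varepsilon(r)<r^{2\alpha}$ for some $\alpha>0$ and all small $r$. Use definable choice to pick $c(r)$ achieving the constant $r^{2\alpha}$, and extend each coordinate of $\varphi_{c(r)}-\id$ from the ball to $\RR^n$ by McShane's formula. For small $r$, the resulting map $\Phi_r-\id$ is $r^\alpha$-Lipschitz, so $\Phi_r$ is a homeomorphism as in (2).
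\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.strat} over $\RR$]
By Lemma~\ref{l.cyl}, some risometry fixing $p$ carries the cylinder over the slice to $(X,S_0,\dots,S_n)$. Theorem~\ref{t.R} gives a definable homeomorphism $\Phi_r$ doing the same near $p$. Apply to $\Phi_r$ the two normalizations in the proof of Lemma~\ref{l.cyl}. The maps $\kappa$ and $\psi_0$ occurring there are now definable, fix the origin, and differ from the identity by maps with small Lipschitz constant. So they are invertible, and for small $r$ the result is as required.
\end{proof}

The authors of \cite{BWH2} expected that Verdier's condition can fail for riso-stratifications. Over $\RR$ it does, as a surface of Brodersen and Trotman \cite{BT} shows.

\begin{exa}\label{exa}
The equation $y^4=t^4x+x^3$ determines a semi-algebraic function $x=f(t,y)$ on $\RR^2$. It is analytic away from the origin and satisfies $f(\lambda^2t,\lambda^3y)=\lambda^4f(t,y)$ for $\lambda>0$, so it is $C^1$. Let $X$ be its graph over $\{y>0\}$. The semi-algebraic $C^1$-diffeomorphism $(t,y,x)\mapsto(t,y,x+f(t,y))$ carries a half-plane to $X$. On each infinitesimal neighbourhood, it is a risometry composed with a real affine map. So in the riso-stratification of $X$, the set $S_1$ is the $t$-axis and $S_2=X$.

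At the point of $X$ over $(\lambda^2,\lambda^3)$, we have $\partial_tf=\lambda^2\,\partial_tf(1,1)\ne0$. As $\lambda\to0$, the angle between the tangent plane and $S_1$ is thus of order $\lambda^2$, while the distance to $S_1$ is of order $\lambda^3$. Hence Verdier's condition fails, and no Lipschitz vector field tangent to $X$ has the value $\partial_t$ at the origin.
\end{exa}

\section{Definable risometries}\label{s.def}

We return to an arbitrary $K$ as in Theorem~\ref{t.def}.

\begin{prop}\label{p.sel}
Every definable coherent family $(I(a))_{a\in D}$ of cosets of modules $N(a)\neq K$ has a definable contracting selection.
\end{prop}

\begin{proof}
Call $(a+N(a)^n)\times I(a)\subseteq K^{n+1}$ a \emph{box}, with \emph{base} $a+N(a)^n$. By coherence,
\begin{equation}\label{e.box}
|z-z'|<|x-x'|\quad\text{whenever $(x,z)$ and $(x',z')$ lie in different boxes.}
\end{equation}
So it suffices to choose, definably in each box, a contracting function on its base whose graph lies in the box. This is trivial when $N(a)=0$, and we discard those boxes. The others are balls, by (P2). Let $\Omega$ be their union. We show by induction on $d=\dim Z$ that, for every definable $Z\subseteq\Omega$, the choice can be made for all boxes meeting $Z$. If $Z$ is finite, we take constant functions.

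Let $d\ge1$, and let $S$ be the set which Theorem~\ref{t.BWH}(3) gives for $Z$ and $d$. The boxes meeting $S$ are dealt with by induction. Let $\beta$ be a box meeting $Z$ but not $S$, and put $\bar V_\beta=\rtsp_\beta(Z)$. By Lemma~\ref{l.cyl}, $Z\cap\beta$ is a union of leaves, all of which are graphs over one ball of dimension $\dim\bar V_\beta\ge d$. As $\dim Z=d$, we have $\dim\bar V_\beta=d$, and there are only finitely many leaves in $Z\cap\beta$.

Suppose first that $\bar V_\beta\subseteq k^n\times\{0\}$. Let $\pi$ be the first coordinate projection, in a fixed list, which is bijective on $\bar V_\beta$. It involves only the $x$-coordinates, and on each leaf, $z$ is a contracting function of $\pi(x)$. Assign to $x$ the mean of the $z$-coordinates of the points of $Z\cap\beta$ lying over $\pi(x)$. This function is definable, uniformly in $\beta$. Since $k$ has characteristic $0$, it is contracting and its graph lies in $\beta$.

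For each remaining box, some projection $(u,z)$ is bijective on $\bar V_\beta$, where $u$ consists of $d-1$ of the $x$-coordinates. Fix $u$, and consider the boxes for which it works. For $c\in K^{d-1}$, let $C_c$ be the set of points of $Z$ which lie in these boxes and satisfy $u=c$. Two points of $C_c$ on the same leaf satisfy
\begin{equation}\label{e.steep}
|x-x'|\le|z-z'|.
\end{equation}
Different leaves have positive distance, so \eqref{e.steep} holds on $C_c$ near each of its points.

\begin{claim*}
The set $C_c$ meets only finitely many boxes, also for $c$ in an elementary extension.
\end{claim*}

Both \eqref{e.box} and the local validity of \eqref{e.steep} pass to elementary extensions. The fibres of $z$ on $C_c$ are discrete, hence finite. Pass to a $1$-h-minimal expansion with $\acl=\dcl$ \cite[Section~4.3]{CHR}. There, $C_c$ is a finite union of graphs of definable functions of $z$. After removing finitely many points, these are continuous, hence locally $1$-Lipschitz. In such an expansion, a locally $1$-Lipschitz definable function is $1$-Lipschitz on each piece of some finite partition \cite[Theorem~5.2.8]{CHR}. So $C_c$ is a finite union of sets on which \eqref{e.steep} holds globally. By \eqref{e.box}, each of them meets at most one box. This proves the claim.

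By (P3), each of these finitely many boxes contains a point of $C_c$ which is algebraic over $K\cup\{c\}$. By compactness, there is a definable subset of $Z$ on which $u$ has finite fibres and which meets all the boxes under consideration. Its dimension is less than $d$, so these boxes are dealt with by induction, too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.def}]
After translations, both maps are colourings of the same ball $U\ni0$. Partition $U$ into finitely many definable sets, on each of which one order is adapted. Starting with the empty map, extend a definable partial solution to these sets one after another, using Lemma~\ref{l.coh} and Proposition~\ref{p.sel} for each coordinate. The result is a definable risometry.

If $\chi$ is riso-trivial along $\bar V$, take a straightener $\psi$ as in Lemma~\ref{l.cyl}. Then $\chi\circ\psi$ is definable, and a definable risometry carrying it to $\chi$ is a definable straightener.
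\end{proof}

\section{Related questions}

Complex analytic germs are subanalytic, so Theorem~\ref{t.R} applies to them. Our proof of Theorem~\ref{t.C}, however, compares valuations on a pure algebraically closed field and is limited to algebraic sets.

\begin{qu}
Does Theorem~\ref{t.C} hold for complex analytic germs?
\end{qu}

Over $\CC$, the proof of Proposition~\ref{p.easy} produces a single trivialization whose distortion tends to $0$ at $p$. Over $\RR$, we obtain one map for each radius.

\begin{qu}
Can the family $(\Phi_r)_r$ in Theorem~\ref{t.R} be replaced by one definable germ $\Phi$ such that $\Phi-\id$ is $r^\alpha$-Lipschitz on the ball of radius $r$, for all small $r$?
\end{qu}

Finally, \cite{BWH2} also constructs riso-stratifications over $\QQ_p$. The relevant residue field then has the definable subgroup $\mathbb{Z}_p$, so (P1) fails and Section~\ref{s.lem} does not apply as it stands. We do not know whether the analogues of Theorems~\ref{t.R} and~\ref{t.def} hold in that setting.

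\end{document}
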